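\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,bm}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{fact}[theorem]{Fact}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\R}{\mathbb R}
\newcommand{\F}{\mathbb F}
\newcommand{\E}{\mathbb E}
\newcommand{\one}{\mathbf 1}
\newcommand{\NP}{\mathsf{NP}}
\newcommand{\cA}{\mathcal A}
\newcommand{\cR}{\mathcal R}
\newcommand{\cV}{\mathcal V}
\newcommand{\bu}{{\bm u}}
\newcommand{\bQ}{{\bm Q}}
\newcommand{\bs}{{\bm\sigma}}
\newcommand{\bp}{{\bm p}}
\newcommand{\ip}[1]{\langle #1\rangle}
\DeclareMathOperator{\poly}{poly}
\DeclareMathOperator{\polylog}{polylog}
\DeclareMathOperator{\Pf}{Pf}
\DeclareMathOperator{\corr}{corr}
\DeclareMathOperator{\spn}{span}

\title{Tight Hardness of Robust Mean Estimation under Resilience,\\ without Small-Set Expansion}
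\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
A distribution is resilient if discarding a small part of it cannot move its mean very far. Resilience makes it possible to estimate the mean when a $\delta$-fraction of the data is corrupted. Hopkins and Li showed that efficient algorithms cannot come within a constant factor of the optimal error, assuming a nonstandard strengthening of the small-set expansion hypothesis.

We remove the expansion hypothesis and quantify the gap. Unless $\NP$ has randomized quasi-polynomial-time algorithms, every efficient estimator loses a factor $\Omega(\sqrt{\log(1/\delta)})$. This holds even for distributions that are $(\sqrt\eta,\eta)$-resilient at every scale $\eta$, and for that class it is tight: the best error achievable in polynomial time is $\Theta(\sqrt{\delta\log(1/\delta)})$, while exhaustive search achieves $O(\sqrt\delta)$. We also show that certifying resilience within the same factor is $\NP$-hard. The main ingredient is a proof system built from Pfaffians, in which a uniquely satisfiable formula has essentially only one approximate proof.
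\end{abstract}

\section{Introduction}

In robust mean estimation we receive samples from a distribution $D$ on $\R^d$, mixed with a $\delta$-fraction of arbitrary outliers, and must approximate the mean of $D$ in Euclidean norm. Polynomial-time algorithms whose error has little or no dependence on $d$ have been known since \cite{DKK16,LRV16}. When $D$ has covariance at most $I$, error $O(\sqrt\delta)$ is achievable efficiently and is statistically optimal \cite{DKK17,SCV18}.

The property that makes the problem statistically solvable is more general than a covariance bound. Steinhardt, Charikar and Valiant \cite{SCV18} called it \emph{resilience}: removing any $\delta$-fraction of $D$ moves the mean by at most some amount $\rho$. Exhaustive search then achieves error $O(\rho)$. We study the following question.
\begin{quote}
How much more error must an efficient algorithm make on resilient distributions?
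\end{quote}

Hopkins and Li \cite{HL19} gave the first reduction to this problem. They showed that the loss is not bounded by a constant, assuming a \emph{Unique} Small-Set Expansion Hypothesis that they introduced for the purpose. They asked whether the uniqueness assumption can be dropped, and whether small-set expansion assumptions can be avoided entirely.

\paragraph{Contributions}
We give a randomized quasi-polynomial-time reduction from 3SAT to robust mean estimation under resilience. It uses no unproved hypothesis. The gap is $\Omega(\sqrt{\log(1/\delta)})$, which matches a polynomial-time algorithm on the class of distributions that the reduction produces. For the problem of \emph{certifying} resilience, which \cite{HL19} proved hard under the small-set expansion hypothesis (SSEH), we obtain the same gap by a deterministic polynomial-time reduction.

\paragraph{Why estimation is harder to reduce to than certification}
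A reduction to certification has to produce a resilient distribution from an unsatisfiable formula, and may produce anything non-resilient from a satisfiable one. A reduction to estimation must respect the promise in both cases. A satisfying assignment has to create one set of outliers that shifts the mean, and what remains after deleting that set must be resilient.

Isolating a satisfying assignment \cite{VV86} is not enough for this. After parallel repetition, a labeling that is honest except in a few coordinates can still satisfy a constant fraction of the constraints, and each such labeling creates its own set of outliers. Most of our work goes into ruling out these labelings.

\paragraph{Open problems}
Our hard distributions need not have bounded moments of order above two, so the bounded-moment question of \cite{HL19} remains open. Section~\ref{sec:open} discusses this and the other limits of our results.

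\subsection{Related Work}

\paragraph{Lower bounds in robust statistics}
To our knowledge \cite{HL19} is the only earlier worst-case reduction to this estimation problem. Hardt and Moitra \cite{HM13} derived hardness of robust subspace recovery from SSEH \cite{RS10}. Other evidence comes from statistical query bounds \cite{DKS17} and, for sparse means, average-case reductions \cite{BB20}. SSEH implies the Unique Games Conjecture, but we know of no converse, so the recently announced proof of that conjecture \cite{Ope26} does not supply the hypotheses of \cite{HL19}. We do not use it.

\paragraph{Higher moments}
Error $o(\sqrt\delta)$ is achievable efficiently when higher moments are certifiably bounded \cite{HL18,KSS18}, which includes all sub-Gaussian distributions \cite{DHPT25}. Certifying moment bounds in general is hard under SSEH or the Exponential Time Hypothesis \cite{BBH12}. Hopkins and Tiegel \cite{HT26} recently improved the dimension-dependent guarantees.

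\paragraph{Sources of our techniques}
Proving hardness of a norm problem by combining a subspace of labelings with an embedding that favors basis vectors follows \cite{GRSW16,BRS15}. Tests whose accepting patterns are orthogonal appear in PCPs for the Hadamard predicate \cite{Cha16}. We measure labelings by a collision probability, as in \cite{DS14}, and our arithmetization is in the style of \cite{BFL91}. Two ideas come from constructions of high-dimensional expanders. Mao \cite{Mao26} uses minors to obtain many functions that are affine along an expanding set of directions, and Golowich \cite{Gol23} obtains expansion from the many decompositions of a low-rank matrix. Section~\ref{sec:unique} combines versions of both.

\subsection{Results}

Samples are \emph{$\delta$-contaminated} samples from $D$ if they are drawn independently from $(1-\delta)D+\delta D'$ for some distribution $D'$.

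\begin{definition}[Resilience]
A random vector $X$ is \emph{$(\rho,\eta)$-resilient} if $\|\E[X\mid A]-\E X\|\le\rho$ for all events $A$ with $\Pr A\ge1-\eta$. It is \emph{$\rho$-resilient at every scale} if it is $(\rho\sqrt\eta,\eta)$-resilient for all $\eta\in(0,1/2]$.
\end{definition}

Throughout, $C$ is a large universal constant and $\delta_0$ is a small one.

\begin{theorem}[Main theorem]\label{thm:main}
Assume $\NP\not\subseteq\mathsf{BPTIME}(2^{\polylog n})$, and fix a rational $\delta\in(0,\delta_0]$. No randomized quasi-polynomial-time algorithm solves the following problem with probability $2/3$.
\begin{quote}
Given $\delta$-contaminated samples from a distribution $D$ that has covariance at most $I$ and is $C/\sqrt{\log(1/\delta)}$-resilient at every scale, estimate its mean within $\sqrt\delta/4$.
\end{quote}
This remains true if the input is an explicit list of $N$ points and $D$ is uniform on $(1-\delta)N$ of them.
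\end{theorem}

The list version, with resilience required only at the single scale $\delta$, is the problem of \cite{HL19}. They rule out error $\beta^*\sqrt\delta$ under $(\alpha\sqrt\delta,\delta)$-resilience, for an absolute constant $\beta^*$ and every constant $\alpha$, at a value of $\delta$ supplied by their hypothesis. Theorem~\ref{thm:main} holds at every small $\delta$, with $\alpha=C/\sqrt{\log(1/\delta)}$. Its assumption is stronger than $\mathsf P\ne\NP$, but is standard and follows from the randomized Exponential Time Hypothesis.

After rescaling, the theorem says that error $c\rho\sqrt{\delta\log(1/\delta)}$ is hard to achieve for distributions that are $\rho$-resilient at every scale, where $c>0$ is universal. This is optimal, by the following fact. It is in the spirit of \cite{SCV18} and we do not claim it as new; a proof is in the appendix.

\begin{fact}\label{fact:upper}
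Let $\delta\le\delta_0$ and let $D$ be $\rho$-resilient at every scale. Given $\rho$ and $\delta$-contaminated samples from $D$, one can estimate the mean within $O(\rho\sqrt{\delta\log(1/\delta)})$, with probability $2/3$, in time $\poly(d/\delta)$.
\end{fact}

Our second theorem removes SSEH from the certification result of \cite{HL19}.

\begin{theorem}\label{thm:cert}
Fix a rational $\delta\in(0,\delta_0]$. Given a list of points in $\mathbb Q^d$, it is $\NP$-hard to distinguish the following cases for its uniform distribution.
\begin{quote}
\textbf{yes:} it is $(C\sqrt{\delta/\log(1/\delta)},\delta)$-resilient.\\
\textbf{no:} it is not $(0.9\sqrt\delta,\delta)$-resilient.
\end{quote}
\end{theorem}

\section{Preliminaries}\label{sec:prelim}

Let $\F$ be a field of size $q\ge4$, a power of two, and let $\chi(a)=(-1)^{\operatorname{Tr}a}$. For an $\F$-vector space $W$, the functions $\chi\circ\sigma$ with $\sigma\in W^*$ are orthonormal under the uniform distribution on $W$.

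\subsection{Maximal correlation}
For finitely supported random variables $A,B$, the squared maximal correlation $\corr(A,B)$ is the least $\lambda\ge0$ such that
\[
\E\big(\E[g(A)\mid B]\big)^2\le\lambda\,\E g(A)^2\qquad\text{whenever }\E g(A)=0 .
\]
It is symmetric in $A$ and $B$, and does not increase when $B$ is replaced by a function of $B$. For independent pairs $(A_i,B_i)$, the correlation between the two tuples is $\max_i\corr(A_i,B_i)$ \cite{Wit75}.

\subsection{Tools from complexity theory}

\begin{fact}[PCP theorem \cite{AS98,ALMSS98}]\label{fact:pcp}
For some $\eta_0>0$ it is $\NP$-hard to distinguish satisfiable 3CNFs from those in which every assignment violates at least an $\eta_0$-fraction of the clauses.
\end{fact}

\begin{fact}[Isolation \cite{VV86}]\label{fact:vv}
There is a randomized polynomial-time map on 3CNFs that preserves unsatisfiability and, with probability $\Omega(1/n)$, sends a satisfiable $n$-variable formula to one with exactly one satisfying assignment.
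\end{fact}

\begin{fact}[Concentration in parallel repetition \cite{Rao11}]\label{fact:rao}
Consider a two-prover game with value at most $v$ and answer sets of size at most $A$, where $A\ge2$. In $k$ parallel copies, the probability of winning at least $(v+\xi)k$ copies is at most $2\exp(-\kappa\xi^3k/\log A)$, where $\kappa>0$ is universal.
\end{fact}

We also need a version of the multilinearity test of \cite{BFL91}, which is proved in the appendix. The distance between two functions is the fraction of points where they differ.

\begin{lemma}\label{lem:ml}
Let $q\ge4M$ and $f:\F^M\to\F$. Let $\nu$ be the sum, over the $M$ coordinate directions, of the fraction of lines in that direction on which $f$ is not affine. If $\nu\le1/16$, then $f$ is within distance $\nu$ of a multilinear polynomial.
\end{lemma}

\section{Conditional Means of Small Sets in a Multi-Scale Embedding}\label{sec:embed}

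Both reductions pass through the following object.

\begin{definition}[Frame system]
A \emph{frame system} consists of a random index $u$, uniform on a finite list, finite label sets $\Lambda_u$, and vectors $h_{u,\sigma}\in\R^d$ for $\sigma\in\Lambda_u$, such that
\begin{equation}\label{eq:bessel}
\E_u\sum_{\sigma\in\Lambda_u}\ip{y,h_{u,\sigma}}^2\le\|y\|^2\qquad\text{for all }y .
\end{equation}
A \emph{solution} is a choice of labels $\sigma^\star(u)\in\Lambda_u$ with $\|\E_uh_{u,\sigma^\star(u)}\|=1$. The system is \emph{$\tau$-flat} if $\E_u\max_{\sigma}|\ip{y,h_{u,\sigma}}|\le\tau$ for all unit $y$. It is \emph{$\tau$-flat off $\sigma^\star$} if this holds with the maximum restricted to $\sigma\ne\sigma^\star(u)$. An empty maximum is $0$.
\end{definition}

We turn a frame system into a distribution by adding up a random subset of the vectors at a random index. The density of the subset ranges over $\log(1/\delta)$ scales. A direction that is concentrated on one label takes large values of a single magnitude, whatever the density. A direction that is spread over many labels has its variance divided among all the scales, so no small set can capture much of it.

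Fix a rational $\delta\le1/4$ and let $L=\lfloor\log_2(1/\delta)\rfloor$. Independently of $u$, choose a density $p$ with
\[
\Pr[p=2^{-j}]=\delta2^j/L\quad(j=1,\dots,L),\qquad p=0\text{ otherwise}.
\]
These probabilities sum to at most $2/L\le1$. Note that $\E p=\delta$ and $\E p^2\le\delta/L$. Given $u$ and $p$, let $(b_\sigma)_{\sigma\in\Lambda_u}$ be $4$-wise independent bits of mean $p$, and put
\[
X=\delta^{-1/2}\sum_{\sigma\in\Lambda_u}(b_\sigma-p)\,h_{u,\sigma}.
\]
We generate the bits from a random polynomial of degree at most three over a binary field. The sample space can then be taken uniform on $N$ outcomes, with $\delta N$ an integer. For fixed $\delta$, the number $N$ is polynomial in the number of indices and in $\max_u|\Lambda_u|$.

\begin{lemma}\label{lem:lb}
We have $\E X=0$ and $\E XX^\top\preceq I$. If $\sigma^\star$ is a solution, then the event $B^\star=\{b_{\sigma^\star(u)}=1\}$ has probability $\delta$, and $\|\E X\one_{B^\star}\|\ge(1-1/L)\sqrt\delta$.
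\end{lemma}
\begin{proof}
Each $b_\sigma-p$ is centered. By pairwise independence and \eqref{eq:bessel}, $\E\ip{y,X}^2\le\delta^{-1}\E[p(1-p)]\,\|y\|^2\le\|y\|^2$. Also $\Pr B^\star=\E p$ and $\E X\one_{B^\star}=\delta^{-1/2}\,\E[p(1-p)]\;\E_uh_{u,\sigma^\star(u)}$.
\end{proof}

In the next two lemmas, assume $\tau\le\delta/\sqrt L$, and that the system is either $\tau$-flat off a solution $\sigma^\star$, or $\tau$-flat. In the second case set $B^\star=\emptyset$.

\begin{lemma}\label{lem:ub}
Every event $B$ disjoint from $B^\star$ satisfies $\|\E X\one_B\|\le(7\sqrt{\Pr B}+\sqrt\delta)/\sqrt L$.
\end{lemma}
\begin{proof}
Fix a unit vector $y$. Write $x_\sigma=\ip{y,h_{u,\sigma}}$ and $r_u=\sum_\sigma x_\sigma^2$, so that $\E r_u\le1$. Split the sum defining $\ip{y,X}$ as $Z_0+Z_1+Z_2$. Here $Z_0$ is the term of $\sigma^\star(u)$, if there is one, $Z_1$ collects the other labels with $x_\sigma^2>2^{-L}r_u$, and $Z_2$ collects the rest.

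Outside $B^\star$ we have $Z_0^2\le p^2r_u/\delta$. By Cauchy--Schwarz, $\E|Z_0|\one_B\le\sqrt{\Pr B/L}$.

The sum $Z_1$ has at most $2^L$ terms, so $\E[Z_1^2\mid u]$ is at most $2^L$ times the largest $x_\sigma^2$ among them. By flatness, $\E|Z_1|\le2^{L/2}\tau\le\sqrt{\delta/L}$.

For $Z_2$, condition on $u$ with $r_u>0$ and on $p=2^{-j}$, and put $v_j=2^{-j}r_u/\delta$. The labels in $Z_2$ satisfy $\sum x_\sigma^4\le2^{-L}r_u^2\le pr_u^2$. The conditional fourth moment of $Z_2$ is therefore at most $\delta^{-2}(3p^2r_u^2+p\sum x_\sigma^4)\le4v_j^2$. Since $\Pr[p=2^{-j}]=r_u/(Lv_j)$,
\[
\Pr[|Z_2|>t\mid u]\le\frac{r_u}{L}\sum_j\min\Big(\frac1{v_j},\frac{4v_j}{t^4}\Big)\le\frac{8r_u}{Lt^2}.
\]
The last step sums two geometric series, split at $v_j=t^2/2$. Hence
\[
\E|Z_2|\one_B\le\int_0^\infty\min\Big(\Pr B,\frac8{Lt^2}\Big)dt\le6\sqrt{\Pr B/L}.
\]
Adding the three bounds proves the lemma.
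\end{proof}

To control very small events as well, we discard a little more mass. The proof is an exhaustion argument of the kind used in Nikishin's theorem.

\begin{lemma}\label{lem:clean}
There is an event $G$ of probability exactly $1-2\delta$ such that the law of $X$ given $G$ has covariance at most $I/(1-2\delta)$ and is $92/\sqrt L$-resilient at every scale. Its mean has norm at least $(1-O(1/\sqrt L))\sqrt\delta$ if the system is flat off a solution, and $O(\sqrt{\delta/L})$ if the system is flat.
\end{lemma}
\begin{proof}
Take a maximal family of disjoint events $B_i$, all disjoint from $B^\star$, with $\|\E X\one_{B_i}\|>16\sqrt{\Pr B_i/L}$. Let $b$ be their total probability. Averaging over random signs shows that $\|\sum_i\pm\E X\one_{B_i}\|\ge16\sqrt{b/L}$ for some choice of signs. Apply Lemma~\ref{lem:ub} to the union of the events of each sign. This gives $16\sqrt b\le14\sqrt b+2\sqrt\delta$, so $b\le\delta$.

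Let $G$ be any event of probability $1-2\delta$ that avoids $B^\star$ and all the $B_i$. The covariance bound follows from Lemma~\ref{lem:lb}. Put $\rho=23/\sqrt L$. By maximality, every $B\subseteq G$ with $\Pr[B\mid G]\le\eta$ has $\|\E[X\one_B\mid G]\|\le\rho\sqrt\eta$. In particular $\mu=\E[X\mid G]$ has norm at most $\rho$. For $\eta\le1/2$, removing $B$ moves the mean by at most $(\rho\sqrt\eta+\rho\eta)/(1-\eta)\le4\rho\sqrt\eta$.

Finally, $(1-2\delta)\mu=-\E X\one_{B^\star}-\E X\one_{G^c\setminus B^\star}$. Lemma~\ref{lem:lb} handles the first term, and the second has norm $O(\sqrt{\delta/L})$ by Lemma~\ref{lem:ub}.
\end{proof}

\paragraph{Rounding}
The reductions round each point to a rational vector within distance $\delta^2$. This changes means and directional standard deviations by at most $\delta^2$, and changes the effect of removing an $\eta$-fraction by at most $4\delta^2\eta$ for $\eta\le1/2$. The constants in our theorems absorb these errors.

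\section{Hardness of Certifying Resilience}\label{sec:cert}

We now build frame systems from games, and deduce Theorem~\ref{thm:cert}. The three lemmas of this section are used again for estimation.

\subsection{Subspace games and their frame systems}

A \emph{subspace game} has an $\F$-vector space $\cV$ and a random question $u$, uniform on a finite list. Each $u$ has a subspace $W_u\subseteq\cV$ and a set $\Lambda_u\subseteq W_u^*$ of allowed labels. The first prover receives $u$ and answers $\sigma(u)\in W_u^*$. The second receives a uniformly random $Q\in W_u$ and answers $F(Q)\in\F$. They win if $\sigma(u)\in\Lambda_u$ and $\sigma(u)(Q)=F(Q)$. A \emph{proof} is a functional $\Pi\in\cV^*$ whose restriction to every $W_u$ is allowed.

Let $(\bu,\bQ)=(u_i,Q_i)_{i\le k}$ consist of $k$ independent copies of $(u,Q)$, and let $\Lambda_\bu=\prod_i\Lambda_{u_i}$. Our Euclidean space is the space of \emph{symmetric} real functions $y(Q_1,\dots,Q_k)$, with $\|y\|^2=\E y(\bQ)^2$. We identify it with $\R^d$ using normalized indicators of orbits. For $\bs\in\Lambda_\bu$, define $h_{\bu,\bs}$ by
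\[
\ip{y,h_{\bu,\bs}}=\E\Big[y(\bQ)\prod_i\chi(\sigma_i(Q_i))\ \Big|\ \bu\Big].
\]

\begin{lemma}\label{lem:frame}
These vectors form a frame system. If $\Pi$ is a proof, then $\bs^\star(\bu)=(\Pi|_{W_{u_i}})_{i\le k}$ is a solution.
\end{lemma}
\begin{proof}
Bessel's inequality on $\prod_iW_{u_i}$, averaged over $\bu$, gives \eqref{eq:bessel}. The function $y^\star(\bQ)=\prod_i\chi(\Pi(Q_i))$ is symmetric and has norm $1$, and $\E_\bu h_{\bu,\bs^\star(\bu)}=y^\star$.
\end{proof}

Let $\Lambda'_\bu$ denote $\Lambda_\bu$ when we are proving flatness, and $\Lambda_\bu\setminus\{\bs^\star(\bu)\}$ when we are proving flatness off $\bs^\star$. A \emph{rule} assigns to each $\bu$ a distribution of $\bs\in\prod_iW_{u_i}^*$, in a way that commutes with permutations of the $k$ coordinates. Given a rule, draw $\bQ$, then draw $\bu$ and $\bu'$ independently conditioned on $\bQ$, and then draw $\bs$ and $\bs'$ independently from the rule at $\bu$ and $\bu'$. The \emph{agreement event} is
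\[
\cA=\{\bs\in\Lambda'_\bu,\ \ \bs'\in\Lambda'_{\bu'},\ \ \sigma_i(Q_i)=\sigma_i'(Q_i)\text{ for all }i\}.
\]

\begin{lemma}\label{lem:collision}
For every unit vector $y$ there is a rule with
\[
\Big(\E_\bu\max_{\bs\in\Lambda'_\bu}|\ip{y,h_{\bu,\bs}}|\Big)^2\le\Pr\cA+\frac1{q-1}.
\]
\end{lemma}
\begin{proof}
Let $\bs$ be a uniformly random maximizer, and let $c$ be the sign of $\ip{y,h_{\bu,\bs}}$. If $\Lambda'_\bu$ is empty, let $\bs=0$ and $c=0$. This is a rule because $y$ is symmetric. The expected maximum equals $\E[y(\bQ)\,c\prod_i\chi(\sigma_i(Q_i))]$. By Cauchy--Schwarz over $\bQ$, its square is at most
\[
\E\Big[cc'\prod_i\chi\big(\sigma_i(Q_i)-\sigma'_i(Q_i)\big)\Big].
\]
Multiplying each $Q_i$ by a nonzero scalar preserves the joint law of $(\bQ,\bu,\bs,\bu',\bs')$. Average over these scalars. The $i$-th factor becomes $1$ if $\sigma_i(Q_i)=\sigma_i'(Q_i)$, and $-1/(q-1)$ otherwise.
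\end{proof}

\subsection{Labelings with many wrong coordinates}

Suppose that for each $u$ some elements of $W_u^*$ are designated \emph{wrong}. Call the game \emph{$K$-sound}, for $K\ge1$, if every strategy satisfies
\[
\Pr[\sigma(u)\text{ is wrong}]\le K\cdot\Pr[\text{the provers lose}].
\]
Let $S$ and $S'$ be the sets of coordinates in which $\bs$ and $\bs'$ are wrong.

\begin{lemma}\label{lem:many}
Suppose the game is $K$-sound, $\dim W_u\le s$ for all $u$, and $\gamma\in(0,1)$. If $k$ exceeds a fixed polynomial in $K$, $1/\gamma$, $s$ and $\log q$, then every rule has $\Pr[\cA\text{ and }|S|>\gamma k]\le1/q$.
\end{lemma}
\begin{proof}
Modify the game by also sending the second prover an independent coin, which is heads with probability $\beta=1/(K+1)$. On tails the predicate is unchanged. On heads the provers win exactly when the first answer is wrong. A strategy that loses the original game with probability $\zeta$ on tails wins the new game with probability at most $(1-\beta)(1-\zeta)+\beta K\zeta=1-\beta$.

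In $k$ copies of the new game, let the first prover answer $\bs$. Let the second sample $(\bu',\bs')$ given $\bQ$ and answer $(\sigma'_i(Q_i))_i$. The event in the lemma is independent of the coins. When it occurs, the provers lose only at coordinates outside $S$ whose coin is heads. By Hoeffding's inequality, with conditional probability at least $1/2$ there are at most $\beta(1-\gamma/2)k$ of these. Fact~\ref{fact:rao} with $\xi=\beta\gamma/2$ now bounds the probability of the event by $4\exp(-\kappa\xi^3k/(s\log q))$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:cert}]
Start from a formula as in Fact~\ref{fact:pcp}. Let $\cV=\F^n$, let $u$ be a random clause, and let $W_u$ be spanned by the basis vectors of its variables. A label is allowed if its values on these vectors lie in $\{0,1\}$ and satisfy the clause. Form the frame system, and output the list of the $N$ values of $X$. The parameters $q$ and $k$ will be constants, so this takes polynomial time.

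A satisfying assignment is a proof. By Lemmas~\ref{lem:frame} and~\ref{lem:lb}, removing $B^\star$ then moves the mean by at least $(1-1/L)\sqrt\delta$, which gives the \textbf{no} case.

Suppose instead that every assignment violates an $\eta_0$-fraction of the clauses. Read an assignment from the values of $F$ on basis vectors, treating values outside $\{0,1\}$ as $0$. On each violated clause the provers lose with probability at least $q^{-3}$. So the game is $(q^3/\eta_0)$-sound with all labels designated wrong. By Lemma~\ref{lem:many} with $\gamma=1/2$ and Lemma~\ref{lem:collision}, the system is $2/\sqrt q$-flat. Choose $q\ge4L/\delta^2$. By Lemma~\ref{lem:ub}, $X$ is $(16\sqrt{\delta/L},\delta)$-resilient.
\end{proof}

\section{Unique SAT and Robust Estimation}\label{sec:unique}

This section proves the following reduction, from which Theorem~\ref{thm:main} follows.

\begin{theorem}\label{thm:reduction}
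Fix a rational $\delta\in(0,\delta_0]$. Given a 3CNF $\varphi$ on $n$ variables with at most one satisfying assignment, one can compute in deterministic time $2^{\polylog n}$ a list of $N$ rational points with the following property. The uniform distribution on some $(1-\delta)N$ of the points has covariance at most $I$, is $C/\sqrt{\log(1/\delta)}$-resilient at every scale, and has a mean $\mu$ with
\[
\|\mu\|\ge0.6\sqrt\delta\ \text{ if $\varphi$ is satisfiable},\qquad\|\mu\|\le0.05\sqrt\delta\ \text{ otherwise}.
\]
\end{theorem}

We need a frame system that is flat off its solution. Lemma~\ref{lem:many} deals with labelings that are wrong in many coordinates. To agree while being wrong in only a few, $\bu$ and $\bu'$ must single out the same few coordinates. By symmetry they cannot do this by position, so they must recognize some rare feature of a question. We will design a game in which $Q$ reveals almost nothing that is typically shared by $u$ and $u'$, apart from a \emph{type}, and we will take $k$ so large that every type occurs many times.

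\subsection{A proof system from Pfaffians}

Let $\cR=\F[z_1,\dots,z_{2m}]/(z_1^2,\dots,z_{2m}^2)$, and split the variables into two halves of size $m$. Let $V$ be the span of the monomials $z_iz_j$ with $i,j$ in the same half. We also view $x\in V$ as a block-diagonal alternating matrix. Let $\cR_0$ be the span of the monomials $z_I$ for which $I$ meets each half in an even number of elements. Define
\[
e(x)=\prod_{i<j}(1+x_{ij}z_iz_j)=\sum_I\Pf(x_I)\,z_I\in\cR_0 .
\]
In characteristic two the Pfaffian $\Pf(x_I)$ is the sum, over perfect matchings of $I$, of the product of the matched entries. For linear forms $b,c$ in the variables of one half,
\begin{equation}\label{eq:exp}
e(x+x')=e(x)e(x'),\qquad b^2=0,\qquad e(bc)=1+bc .
\end{equation}
The last identity holds because the matrix of $bc$ has rank at most two, so its larger Pfaffians vanish.

A \emph{table} is a functional $H\in\cR_0^*$, that is, an array of values $H(I)=H(z_I)$. Its \emph{encoding} is the multilinear function $x\mapsto H(e(x))$ on $V$. Distinct tables have distinct encodings.

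Call a bijection $\pi$ of $V$ \emph{admissible} if it is a composition of translations, rescalings $z_i\mapsto az_i$ with $a\ne0$, and permutations of the variables that preserve or exchange the halves. For each such $\pi$ there is a linear map $\hat\pi$ on $\cR_0$ with $e(\pi x)=\hat\pi e(x)$. For translations this follows from \eqref{eq:exp}, and the other generators are algebra automorphisms.

A \emph{check} $\theta$ on a family of functions $f_t:V\to\F$ consists of $s$ pairs $(t_i,\pi_i)$, with $\pi_i$ admissible, and for each $x\in V$ a predicate on the values $f_{t_1}(\pi_1x),\dots,f_{t_s}(\pi_sx)$.

\begin{lemma}\label{lem:pcp}
There is a universal constant $s\ge5$ with the following property. Given a 3CNF $\varphi$ on $n$ variables, there is $m=O(\log n)$ such that for every power of two $q\ge Cm^2$ one can construct a set $\Theta$ of $q\cdot\poly(m)$ checks on $\poly(m)$ functions, with predicates computable in time $\poly(n,q)$, satisfying the following.
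\begin{enumerate}
\item Each satisfying assignment determines tables whose encodings pass every check at every $x$.
\item If functions $f_t$ fail each check on at most an $\epsilon$-fraction of $x$, where $\epsilon\le q^{-3}$, then for some satisfying assignment every $f_t$ is within distance $q^2\epsilon$ of the corresponding encoding.
\end{enumerate}
\end{lemma}
\begin{proof}
There are two kinds of checks. For each $t$, coordinate vector $z_iz_j$ of $V$, and $a\in\F$, a \emph{line check} tests that
\[
f_t(x+az_iz_j)=(1+a)f_t(x)+af_t(x+z_iz_j).
\]
The remaining $\poly(m)$ checks are \emph{identities}. Each has $O(1)$ terms, and each term is a scalar times at most two factors, each factor being a queried value or the encoding of a known table. We pad all checks to the same number $s$ of queries.

Let $M=\dim V\le m^2$. Under the hypothesis of part 2, at most a $q\epsilon$-fraction of the lines in each direction are non-affine. By Lemma~\ref{lem:ml}, each $f_t$ is within $Mq\epsilon\le q^2\epsilon$ of a multilinear polynomial. Since the maps $\pi_i$ are bijections, these polynomials satisfy each identity on a fraction at least $1-\epsilon-sq^2\epsilon>1/2$ of the points. An identity has degree at most $2M\le q/2$ in $x$, so by the Schwartz--Zippel lemma it holds everywhere. It therefore suffices to give identities whose multilinear solutions correspond exactly to the satisfying assignments.

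\emph{Forcing encodings.} On multilinear $f$, the difference $\partial_{ij}f(x)=f(x+z_iz_j)+f(x)$ is the derivative in $x_{ij}$. For distinct indices in one half, require
\[
\partial_{ij}\partial_{ik}f_t=0,\qquad\partial_{ij}\partial_{kl}f_t=\partial_{ik}\partial_{jl}f_t .
\]
The first condition says that every monomial of $f_t$ is a matching. The second says that re-pairing two edges within a half preserves the coefficient, so the coefficient depends only on the set of matched indices. Together they say exactly that $f_t$ encodes a table.

\emph{Operations on tables.} Let $f$ encode $H$. The encoding of each of the following tables is a linear combination of at most two functions $f\circ\pi$.
\begin{itemize}
\item $H$ with its variables permuted admissibly.
\item $(P_iH)(I)=\one[i\in I]\,H(I)$. Its encoding is $(f\circ\pi+f)/(a+1)$, where $\pi$ rescales $z_i$ by some $a\notin\{0,1\}$.
\item $(\partial_{ij}H)(I)=\one[i,j\notin I]\,H(I\cup\{i,j\})$. Its encoding is $\partial_{ij}f$.
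\end{itemize}
So any linear equation between tables that uses $O(1)$ of these operations is an identity.

\emph{The assignment.} Pad $\varphi$ with variables that are forced to be false, so that its literals are the strings in $\{0,1\}^\ell$, with negation flipping the first bit. Let $m=6\ell$, and divide the first half into $3\ell$ pairs. A union of pairs then represents a triple $(l_1,l_2,l_3)$ of literals.

Introduce tables $A_1,A_2,A_3,B_0,\dots,B_3$, each required to be annihilated by $P_i$ for all $i$ in the second half. Impose the following on $A_1$.
\begin{itemize}
\item $P_iA_1=P_jA_1$ for every pair $\{i,j\}$. Thus $A_1$ is supported on unions of pairs.
\item $\partial_{ij}A_1+(1+P_i)A_1=0$ for the pairs representing bits of $l_2$ and $l_3$.
\item For the pair representing the first bit of $l_1$, the table $\partial_{ij}A_1+(1+P_i)A_1$ is the indicator of the unions of pairs that avoid $\{i,j\}$.
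\end{itemize}
These say exactly that $A_1(l_1,l_2,l_3)=w(l_1)$ for some $\F$-valued $w$ with $w(l)+w(\bar l)=1$. Require $A_2$ and $A_3$ to be the permuted copies of $A_1$ with values $w(l_2)$ and $w(l_3)$.

\emph{The clauses.} Require $B_0$ to be the indicator of the clauses of $\varphi$ and of the triples $(l,\bar l,\bar l)$, and require $B_3=0$. It remains to enforce $B_r(I)=B_{r-1}(I)A_r(I)$ for $r=1,2,3$. Index a table by two even sets $I,I'\subseteq[m]$, one for each half. Introduce tables $H_{r,0},\dots,H_{r,m}$ with
\[
H_{r,0}(I,I')=B_{r-1}(I)A_r(I')+B_r(I),\qquad H_{r,j}=(1+P_j+P_{m+j})H_{r,j-1},\qquad H_{r,m}=0 .
\]
The first equation is an identity with two-factor terms, since the encoding of a product of tables on different halves is the product of their encodings. The operator $1+P_j+P_{m+j}$ keeps exactly the entries where $I$ and $I'$ agree on $j$. So the last equation says that $H_{r,0}(I,I)=0$ for all $I$, as desired.

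Altogether, $w(l_1)w(l_2)w(l_3)=0$ on the support of $B_0$. The triples $(l,\bar l,\bar l)$ force $w$ to take values in $\{0,1\}$. Hence $w$ is the indicator of the false literals of a satisfying assignment. Conversely, each such $w$ determines all the tables, and these satisfy all the checks.
\end{proof}

\subsection{An expanding subspace game}

Let $\cV$ be a direct sum of copies of $\cR_0$, one for each table, and write $[v]_t$ for $v$ placed in copy $t$. A \emph{type} is a pair $(\theta,\lambda)\in\Theta\times\F^s$. There are $T=|\Theta|q^s$ types. If $\theta$ has queries $(t_i,\pi_i)$, define the linear map
\[
\Phi_{\theta,\lambda}:\cR_0\to\cV,\qquad\Phi_{\theta,\lambda}(v)=\sum_{i\le s}\lambda_i[\hat\pi_iv]_{t_i}.
\]
To draw a question, choose $\theta\in\Theta$ and $x\in V$ uniformly, and continue in one of two ways.
\begin{itemize}
\item With probability $q^{-6}$, ask the \emph{check question} $u=(\theta,x)$. Its subspace is $W_u=\{\Phi_{\theta,\lambda}(e(x)):\lambda\in\F^s\}$. A label is allowed if its values on the vectors $[e(\pi_ix)]_{t_i}$ satisfy the predicate of $\theta$ at $x$.
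\item Otherwise ask a \emph{mixing question}. It also includes a uniform $\lambda\in\F^s$, uniform linear forms $b,c_1,c_2$ on the first half, and uniform linear forms $b',c_1',c_2'$ on the second. All labels are allowed, and
\[
W_u=\Phi_{\theta,\lambda}\big(e(x)\cdot\spn\{1,\,bc_1,\,bc_2,\,b'c_1',\,b'c_2'\}\big).
\]
\end{itemize}
For a check question we generate $Q$ by choosing $\lambda$ uniformly. In either case, then, a round of the game has a uniformly random type $(\theta,\lambda)$.

Assume that $\varphi$ has at most one satisfying assignment. If it has one, its tables define a proof $\Pi\in\cV^*$, and we designate every label other than $\Pi|_{W_u}$ as wrong. If it has none, every label is wrong.

\begin{lemma}\label{lem:sound}
The game is $K$-sound for $K=q^{s+10}|\Theta|$.
\end{lemma}
\begin{proof}
Suppose a strategy loses with probability $\zeta$, and put $\epsilon=q^{s+6}|\Theta|\zeta$. We must bound the probability of a wrong label by $K\zeta=q^4\epsilon$, so we may assume $\epsilon\le q^{-3}$.

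Call $u$ \emph{good} if $\sigma(u)$ is allowed and equals $F$ on all of $W_u$. Since $|W_u|\le q^s$, a question fails to be good with probability at most $q^s\zeta\le\epsilon$. Moreover, for each $\theta$, the question $(\theta,x)$ is good for all but an $\epsilon$-fraction of $x$. So Lemma~\ref{lem:pcp} applies to $f_t(x)=F([e(x)]_t)$. It shows that $\varphi$ is satisfiable and that, for each $\theta$, we have $F=\Pi$ on $W_{(\theta,x)}$ for all but a fraction $\epsilon+sq^2\epsilon\le q^3\epsilon$ of $x$.

By \eqref{eq:exp}, the subspace of a mixing question is spanned by the five vectors $\Phi_{\theta,\lambda}(e(x+\omega))$ with $\omega\in\{0,bc_1,bc_2,b'c_1',b'c_2'\}$. Each lies in $W_{(\theta,x+\omega)}$, and $x+\omega$ is uniform. Hence a random question has a wrong label with probability at most $\epsilon+5q^3\epsilon\le q^4\epsilon$.
\end{proof}

\begin{lemma}\label{lem:expand}
Conditioned on any type, $\corr(u,Q)\le18/q$.
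\end{lemma}
\begin{proof}
Fix the type. Then $Q=\Phi_{\theta,\lambda}(v)$, where $v=e(x)$ for a check question, and
\[
v=e(x)\,(\alpha_0+\alpha_1bc_1+\alpha_2bc_2+\alpha_1'b'c_1'+\alpha_2'b'c_2')
\]
for a mixing question, with five uniform coefficients. It suffices to bound $\corr(u,v)$.

Begin with mixing questions, conditioned on the event $\Gamma$ that $\alpha_0$, $(\alpha_1,\alpha_2)$ and $(\alpha_1',\alpha_2')$ are all nonzero. Then
\[
v=\alpha_0\,e(x)(1+\omega+\omega'),\qquad\omega=bc,\quad\omega'=b'c',
\]
where $c=(\alpha_1c_1+\alpha_2c_2)/\alpha_0$ and $c'$ is defined similarly. The variables $\alpha_0,x,b,c,b',c'$ are independent and uniform on their ranges.

\emph{The linear forms are hidden.} For $a\in\F$, the map $(b,c)\mapsto(b+ac,c)$ preserves the uniform distribution and fixes $\omega$. So $\E[g(b)\mid\omega]=\E[\frac1q\sum_ag(b+ac)\mid\omega]$. The forms $b+ac$ are pairwise independent, which gives $\corr(b,\omega)\le1/q$.

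Now draw two copies $c,\tilde c$ independently given $(b,c_1,c_2)$. Their coefficient vectors are proportional with probability $1/(q+1)$. Otherwise $b,c,\tilde c$ are independent. So every $Y$ with $\E Y(\omega)=0$ has $\E\,Y(bc)Y(b\tilde c)\le(\frac1{q+1}+\frac1q)\,\E Y^2$. That is,
\begin{equation}\label{eq:forms}
\corr\big((b,c_1,c_2),\omega\big)\le2/q .
\end{equation}
The same holds on the second half.

\emph{The base point is hidden.} For $a\ne0$ put $x_a=x+(1+a)\omega+(1+a^{-1})\omega'$. By \eqref{eq:exp},
\begin{align*}
e(x)(1+\omega+\omega')&=e(x_a)\,\big(1+(1+a)\omega\big)\big(1+(1+a^{-1})\omega'\big)(1+\omega+\omega')\\
&=e(x_a)\,(1+a\omega+a^{-1}\omega').
\end{align*}
Indeed, the coefficient of $\omega\omega'$ is $(1+a)(1+a^{-1})+(1+a)+(1+a^{-1})=0$. Thus the measure-preserving map $(x,c,c')\mapsto(x_a,ac,a^{-1}c')$ fixes $v$, and
\[
\E[g(x)\mid v]=\E\Big[\frac1{q-1}\sum_{a\ne0}g(x_a)\ \Big|\ v\Big].
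\]
For $a\ne\tilde a$, the point $x_a$ is uniform, and $x_{\tilde a}-x_a$ is independent of it and distributed as $\omega+\omega'$. A character of $V$ is indexed by a block-diagonal alternating matrix $\Xi$, and its expectation at $\omega+\omega'$ is $q^{-\operatorname{rank}\Xi}$. So $\E\,g(x_a)g(x_{\tilde a})\le\E g^2/q$ whenever $\E g=0$. Therefore
\begin{equation}\label{eq:base}
\corr(x,v)\le\frac1{q-1}+\frac1q\le3/q .
\end{equation}

\emph{Combining the two.} Write a mean-zero function of $u$ as an orthogonal sum $g=g_0(x)+g_1$, with $\E[g_1\mid x]=0$. Apply \eqref{eq:base} to $g_0$. For $g_1$, condition on $x$ and $\alpha_0$, and apply \eqref{eq:forms} to the two independent halves. This gives $\corr(u,v)\le6/q$ conditioned on $\Gamma$. The event $\Gamma$ is independent of $u$ and fails with probability at most $2/q$. So $\corr(u,v)\le8/q$ for mixing questions.

\emph{Adding the check questions.} Let $y(v)$ have mean zero. Let $\bar y$ and $\Delta$ be its mean and variance conditioned on a mixing question, so that $\Delta\le2\E y^2$. A mixing question uses the coefficients $(1,0,0,0,0)$ with probability $q^{-5}$. Hence $\E_x(y(e(x))-\bar y)^2\le q^5\Delta$, and
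\[
\E\big(\E[y\mid u]\big)^2\le\E\big(\E[y\mid u]-\bar y\big)^2\le\frac8q\Delta+q^{-6}q^5\Delta\le\frac{18}q\,\E y^2.\qedhere
\]
\end{proof}

\subsection{Labelings with few wrong coordinates}

\begin{lemma}\label{lem:flat}
For some $k=\poly(q)$, the frame system of this game is $\sqrt{50/q}$-flat if $\varphi$ is unsatisfiable, and $\sqrt{50/q}$-flat off $\bs^\star$ if $\varphi$ has exactly one satisfying assignment.
\end{lemma}
\begin{proof}
By Lemma~\ref{lem:collision} it suffices to show that $\Pr\cA\le48/q$ for every rule. Put $\gamma=1/(qT)$. Take $k$ large enough that Lemma~\ref{lem:many} applies and that, with probability at least $1-1/q$, every type occurs in at least $k/(2T)$ coordinates. Since $K$ and $T$ are polynomial in $q$, so is $k$.

If $\varphi$ is unsatisfiable then $S=[k]$, and Lemma~\ref{lem:many} gives $\Pr\cA\le1/q$.

Suppose $\varphi$ is satisfiable. By Lemma~\ref{lem:many}, the part of $\cA$ where $|S|$ or $|S'|$ exceeds $\gamma k$ has probability at most $2/q$. On $\cA$ both sets are nonempty, because the label $\bs^\star$ is excluded.

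Let $J=\{i:\sigma_i(Q_i)\ne\Pi(Q_i)\}\subseteq S$, and define $J'$ likewise. Given $(\bu,\bs)$, each $i\in S$ lies outside $J$ with probability $1/q$. By Markov's inequality, $|J|\ge|S|/2$ and $|J'|\ge|S'|/2$ except with probability $4/q$. On $\cA$ we have $J=J'$, so these two bounds imply $|S\cap S'|\ge\frac12\sqrt{|S||S'|}$. Define
\[
g(\bu)=\E\Big[\frac{\one_S}{\sqrt{|S|}}\cdot\one\{1\le|S|\le\gamma k\}\ \Big|\ \bu\Big]\in\R^k .
\]
Then $\|g\|\le1$, and we have shown that
\[
\Pr\cA\le\frac6q+2\,\E\ip{g(\bu),g(\bu')}=\frac6q+2\,\E\big\|\E[g\mid\bQ]\big\|^2 .
\]

Let $\bp$ be the vector of the $k$ types. Given $\bp$, the pairs $(u_i,Q_i)$ are independent. Applying Lemma~\ref{lem:expand} and the product rule for maximal correlation to each entry of $g$ gives
\[
\E\big\|\E[g\mid\bQ]\big\|^2\le\E\big\|\E[g\mid\bQ,\bp]\big\|^2\le\E\big\|\E[g\mid\bp]\big\|^2+\frac{18}q .
\]
The entries of $\E[g\mid\bp]$ are nonnegative and sum to at most $\sqrt{\gamma k}$. Because the rule commutes with permutations, coordinates of equal type have equal entries. If every type occurs at least $k/(2T)$ times, each entry is therefore at most $2T\sqrt{\gamma/k}$, and the squared norm is at most $2T\gamma=2/q$. The remaining $\bp$ contribute at most $1/q$. Hence $\Pr\cA\le6/q+2\cdot21/q=48/q$.
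\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:reduction}]
Use the embedding of Section~\ref{sec:embed} with parameter $\delta/2$, so that $L=\lfloor\log_2(2/\delta)\rfloor$. Let $q$ be the least power of two with $q\ge Cm^2$ and $\sqrt{50/q}\le\delta/(2\sqrt L)$. Then $q=O_\delta(\log^2n)$. Build the frame system of Lemma~\ref{lem:flat}, and output the $N$ values of $0.9X$.

A question of the game is described by $O(m^2\log q)$ bits. So the number of indices $\bu$, the number of labels, the dimension $d$, and the running time are all $2^{\poly(q)}=2^{\polylog n}$.

Lemma~\ref{lem:clean} gives a sublist of exactly $(1-\delta)N$ points with the required covariance and resilience. If $\varphi$ is satisfiable, its mean has norm at least $0.9(1-O(1/\sqrt L))\sqrt{\delta/2}$. Otherwise the norm is $O(\sqrt{\delta/L})$. Since $0.9/\sqrt2>0.63$, both bounds hold once $\delta_0$ is small enough.
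\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Uniform samples from the list in Theorem~\ref{thm:reduction} are $\delta$-contaminated samples from a distribution that satisfies the promise. An estimate with error at most $\sqrt\delta/4$ has norm at least $0.35\sqrt\delta$ if $\varphi$ is satisfiable, and at most $0.3\sqrt\delta$ otherwise. A quasi-polynomial-time estimator, in either input model, thus decides formulas with at most one satisfying assignment in randomized time $2^{\polylog n}$. Cut it off at this time bound, and reduce its error probability to $2^{-n}$ by repetition. Running it on $O(n)$ independent outputs of Fact~\ref{fact:vv} decides 3SAT.
\end{proof}

\section{Conclusion and Open Problems}\label{sec:open}

For distributions that are resilient at every scale, Theorem~\ref{thm:main} and Fact~\ref{fact:upper} determine the error of efficient estimators up to a constant factor, under a standard assumption. We were not able to settle the following questions.
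\begin{itemize}
\item Is estimation hard under randomized \emph{polynomial}-time reductions? Our reduction is quasi-polynomial for two reasons: the encoding has length $q^{\Theta(\log^2n)}$, and $k$ must exceed the number of types.
\item Is error $o(\sqrt\delta)$ hard to achieve under bounded fourth moments? Our embedding spreads variance across many scales, which controls conditional means but not higher moments.
\item If resilience is assumed only at the single scale $\delta$, our lower bound still applies but Fact~\ref{fact:upper} does not. Is the loss then polynomial in $1/\delta$?
\end{itemize}

\appendix
\section{Omitted Proofs}

\begin{proof}[Proof of Lemma~\ref{lem:ml}]
First suppose that a function $f$ of at most $M$ variables is at distance $\rho\le1/2$ from a multilinear $g$. We claim that $\rho\le\nu$. Let $B=\{f\ne g\}$. On a line where $f$ is affine, $B$ has density $0$, $1-1/q$ or $1$, so the variance of $\one_B$ is at most $1/q$ times its density. On any other line the variance is at most $1/4$. The Efron--Stein inequality gives $\rho/2\le\rho(1-\rho)\le\nu/4+M\rho/q$, and the claim follows from $q\ge4M$.

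We now prove the conclusion for $j\le M$ variables under the hypothesis $\nu\le\frac18(1-1/q)^j$, by induction on $j$. This suffices because $(1-1/q)^M\ge3/4$. The case $j=0$ is trivial. Let $\nu_j$ be the contribution of the last direction to $\nu$. The $q$ slices obtained by fixing the last variable have average parameter $\nu-\nu_j$, so two of them have parameter at most $(\nu-\nu_j)q/(q-1)$. Correct these two slices by induction, and interpolate affinely between them. The result is multilinear and is within distance $\nu_j+2(\nu-\nu_j)q/(q-1)\le3\nu\le1/2$ of $f$. Now apply the claim.
\end{proof}

\begin{proof}[Proof of Fact~\ref{fact:upper}]
For the analysis, translate and rescale so that $X\sim D$ has mean zero and $\rho^2=1/2$. For a unit vector $v$ and $t>0$, let $p=\Pr[\ip{v,X}>t]$. If $p\le1/2$, resilience at scale $p$ gives $pt\le\rho\sqrt p$. If $p>1/2$, resilience at scale $1/2$ gives $t\le\rho$. In both cases $p\le\rho^2/t^2$. Hence $\Pr[|\ip{v,X}|>t]\le\|v\|^2/t^2$ for every $v$.

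Let $\Sigma\succeq0$ have trace $1$, let $v\sim\mathcal N(0,\Sigma)$, and put $M=\delta^{-2}$. A standard Gaussian exceeds $1$ in absolute value with probability more than $1/4$. With Jensen's inequality, this gives
\[
\E\min(X^\top\Sigma X,M)\le4\,\E\min(\ip{v,X}^2,M)\le4\,\E_v\int_0^M\min\Big(1,\frac{\|v\|^2}t\Big)dt\le4(1+\ln M)=:\kappa .
\]
In particular $\Pr[X^\top\Sigma X>M]\le\kappa\delta^2\le\delta$.

Fix a ball of probability at least $1-\delta$. Consider the weights $w:\R^d\to[0,1]$ supported on that ball with $\E w(X)\ge1-2\delta$. They form a convex, weak-$*$ compact set. We have shown that for each $\Sigma$ some such $w$ has $\E[w(X)X^\top\Sigma X]\le\kappa$. By the minimax theorem, a single $w$ has $\E[w(X)XX^\top]\preceq\kappa I$.

Let $D_w$ be $D$ reweighted by $w$. Its covariance is at most $2\kappa I$. Integrating the tail bound gives $\|\E(1-w(X))X\|\le2\sqrt{2\delta}$, so the mean of $D_w$ has norm $O(\sqrt\delta)$. Our samples are $3\delta$-contaminated samples from $D_w$. For covariance at most $2\kappa I$, the polynomial-time algorithm of \cite{DKK17} has error $O(\sqrt{\kappa\delta})=O(\sqrt{\delta\log(1/\delta)})$.
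\end{proof}

\end{document}
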